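\documentclass[a4paper,10pt]{article}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[margin=2.6cm]{geometry}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\ep}{\varepsilon}
\newcommand{\te}{\tilde\varepsilon}
\newcommand{\EE}{\mathcal{E}}
\newcommand{\NN}{\mathcal{N}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\DD}{\mathcal{D}}
\newcommand{\LL}{\mathcal{L}}
\newcommand{\BB}{\mathcal{B}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\av}[1]{\left\langle #1\right\rangle}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\Rem}{Rem}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}{Proposition}[section]
\newtheorem{corollary}{Corollary}[section]
\newtheorem{lemma}{Lemma}[section]

\title{The crystalline ground state of phase-field crystal energies in two and three dimensions: weak crystallization regimes}
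\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove crystallization for two standard rotation-invariant phase-field crystal energies close to the onset of order. For the classical planar model the ground state is exactly a hexagonal crystal, in the whole open range of scaled parameters predicted by Landau theory. For the model with a quartic gradient term it is exactly a simple cubic crystal in three dimensions, and a square crystal in two. The comparison is with all periodic fields, of arbitrary period, and the ground state is unique up to isometries. The proof rests on sharp lower bounds for the interaction energy in terms of pairs of Fourier modes.
\end{abstract}

\section{Introduction}

\subsection{Physical background}

The crystallization problem asks why an energy invariant under all isometries should have periodic minimizers, see the review \cite{BL}. For point particles there are positive answers in the plane \cite{BDP,MS,Th}, in three dimensions with a three-body term \cite{FT}, and in dimensions $8$ and $24$ \cite{CKMRV}. For some isotropic sharp interface energies the minimizers are known to be lamellae, which depend on one variable only \cite{DR,Re}.

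In Landau's theory of freezing (see \cite{AM}) the unknown is a density field, and the crystal is a superposition of waves of a preferred length. The usual form of this theory today is the phase-field crystal (PFC) model \cite{EG,EKHG}, which shares its energy with the Swift--Hohenberg equation. One minimizes
\begin{equation}\label{PFC}
\mathcal F(\phi)=\av{\tfrac12(\Delta\phi+\phi)^2+\tfrac14(\phi^2-r)^2}\quad\text{under the constraint}\quad\av\phi=\bar\phi,
\end{equation}
where the brackets denote the spatial mean. Its use in materials science rests on the expectation that the planar ground state is hexagonal in a large region of parameters. Square symmetry is obtained by replacing $\phi^4$ by $|\nabla\phi|^4$. This gives the square PFC model \cite{FSWW,WPV}, whose energy also describes convection between poorly conducting plates \cite{Pr}.

The phase diagrams of these models come from simulations and from the comparison of a few trial states. Global minimality has been established for the constant state \cite{IZ,SCN}, and the rigorous determination of the patterned regions is described as open in \cite{IZ}. Validated numerics give hexagonal critical points on small tori, but cannot exclude better competitors \cite{MCL}. The purpose of this paper is to prove that, near onset, the crystals are the global minimizers, uniformly in the volume.

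\subsection{Model}

We write $L=1+\Delta$. A function on $\R^d$ is called periodic if it is invariant under \emph{some} lattice of rank $d$. For real periodic $u\in H^2_{\rm loc}(\R^d)$ and $\ep>0$ we consider
\begin{align}
\EE_\ep(u)&=\av{\tfrac12(Lu)^2-\tfrac{\mu\ep^2}2u^2-\tfrac\ep3u^3+\tfrac14u^4},&&d=2,\label{hex}\\
\EE_\ep(u)&=\av{\tfrac12(Lu)^2-\tfrac{\ep^2}2u^2+\tfrac14|\nabla u|^4},&&d\in\{2,3\}.\label{cub}
\end{align}
We call these the hexagonal and the cubic case. In both,
\[
\ep^{-4}\EE_\ep(\ep v)=\frac1{2\ep^2}\av{(Lv)^2}+\NN(v),
\]
with $\NN(v)=\av{-\frac\mu2v^2-\frac13v^3+\frac14v^4}$ and $\NN(v)=\av{-\frac12v^2+\frac14|\nabla v|^4}$ respectively.

The limiting crystal is
\[
U_0(x)=a\sum_{k\in\mathcal K}e^{ik\cdot x},\qquad e_0=\NN(U_0).
\]
In the cubic case $\mathcal K$ consists of the coordinate vectors and their opposites, $a=(2d+1)^{-1/2}$ and $e_0=-d/(4d+2)$. In the hexagonal case $\mathcal K\subset\R^2=\mathbb C$ is the set of sixth roots of unity. There we assume
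\begin{equation}\label{range}
-\frac8{135}<\mu<\frac{14+6\sqrt6}{15},
\end{equation}
and we define $a$ and compute $e_0$ by
\begin{equation}\label{amu}
\mu=15a^2-2a,\qquad \frac4{45}<a<\frac{4+\sqrt6}{15},\qquad e_0=2a^3-\frac{45}2a^4.
\end{equation}

Let $\Lambda$ be the period lattice of $U_0$. The nonzero frequencies of a $\Lambda$-periodic function lie in $\mathcal K$ or have length at least $\sqrt2$. A function is \emph{symmetric} if it is invariant under all isometries that preserve $U_0$. Finally we set
\[
\OO(U)=\{U\circ g:\ g\text{ an isometry of }\R^d\},\qquad \dist_x(v,U)=\min_{W\in\OO(U)}\|v-W\|_{L^2(B(x,1))}.
\]

\subsection{Main results}

\begin{theorem}[Exact crystallization]\label{th1}\mbox{}\\
Consider \eqref{hex} under assumption \eqref{range}, or \eqref{cub} with $d=2$ or $3$. There is $\ep_0>0$ such that for $0<\ep<\ep_0$ there is a smooth function
\[
u_\ep(x)=\ep\,\theta_\ep\,U_\ep(\kappa_\ep x),\qquad U_\ep\text{ symmetric},\qquad |\theta_\ep-1|+|\kappa_\ep-1|+\|U_\ep-U_0\|_{C^4}=O(\ep^2),
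\]
for which
\[
\EE_\ep(u)\ge\EE_\ep(u_\ep)\quad\text{for every periodic }u\in H^2_{\rm loc}(\R^d).
\]
Equality holds if and only if $u\in\OO(u_\ep)$.
\end{theorem}

The number $\ep_0$ does not depend on the period of $u$. Thus on every torus that fits the crystal, however large, the minimizers are perfect crystals. On other tori we have a quantitative statement.

\begin{theorem}[Stability and thermodynamic limit]\label{th2}\mbox{}\\
Under the same assumptions there are $c,C,N_0>0$, independent of $\ep<\ep_0$, with the following properties.
\begin{enumerate}
\item Every periodic critical point $u$ of $\EE_\ep$ satisfies
\begin{equation}\label{stab}
\EE_\ep(u)-\EE_\ep(u_\ep)\ge c\,\ep^2\av{\dist_x(u,u_\ep)^2}.
\end{equation}
\item If $u$ minimizes $\EE_\ep$ on $\R^d/N\Z^d$, for any real $N\ge N_0$, then
\[
0\le\EE_\ep(u)-\EE_\ep(u_\ep)\le C\ep^2N^{-2},\qquad\int_{[0,N]^d}\dist_x(u,u_\ep)^2\,dx\le CN^{d-2}.
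\]
\end{enumerate}
\end{theorem}

For the constrained problem we deduce the following.

\begin{corollary}[The hexagonal phase of the PFC model]\label{cor}\mbox{}\\
Let $d=2$ and let $I$ be a compact subset of $\big(\frac{37}{15},\frac{57+18\sqrt6}5\big)$. If $r>0$ is small enough and $r/\bar\phi^2\in I$, the infimum of \eqref{PFC} over all periodic fields of mean $\bar\phi$ is attained. The minimizer is unique up to isometries and is a hexagonal crystal.
\end{corollary}

Let us describe the ideas of the proofs. We start from the method by which Rougerie \cite{Ro} obtained the giant vortex state of a rotating condensate. There the quadratic energy is diagonal in a Fourier basis and confines the minimizer to a large, almost degenerate family of modes. The quartic energy is then written as a sum of squares of pair amplitudes, of which only the one with zero total momentum is kept \cite[Lemma 3.1]{Ro}. In our problem the degenerate family is the sphere $|k|=1$, and the corresponding inequality is
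\begin{equation}\label{pairs}
\av{v^4}=\sum_q\Big|\sum_{k+l=q}\hat v_k\hat v_l\Big|^2\ge\av{v^2}^2.
\end{equation}

Such a bound is sharp for a single complex mode, but not for a crystal. However, four wave vectors with sum zero can be split into two pairs in three ways. We share their interaction among the three pairings so that the discarded terms remain nonnegative and vanish on the crystal. In three dimensions this comes down to an explicit polynomial identity, Lemma \ref{lem:id}. The same freedom is called crossing symmetry in the bootstrap literature, where it is used to bound eigenvalues and overlap integrals of Laplacians \cite{BB,BH}.

The discarded squares control the mean square distance to a crystal whose position and orientation are chosen \emph{locally}. This plays the part of a Peierls condition. To pass from $\ep=0$ to $\ep>0$ we show that the error is a small multiple of the same distance. The reason is that the exact crystal is free of stress, so that the terms of first order are divergences. No assumption is made on dislocations or grain boundaries.

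\subsection{Discussion}

Apart from its endpoints, the range \eqref{range} cannot be enlarged. Below it, $\NN$ is positive on every nonzero multiple of the hexagonal profile. Above it, stripes have limiting energy $-\mu^2/6$, which is lower than that of hexagons. These are the thresholds of the formal one-mode calculation, see \cite{EG} and, for a related energy, \cite{CMW}.

To our knowledge Theorem \ref{th1} is the first proof of crystallization for a PFC energy in two or three dimensions. It differs from \cite{DR,Re} in that all translation symmetries are broken. It differs from the results on particle systems in that the sites themselves have to emerge from a smooth field.

Our results are restricted to small $\ep$. We also do not treat \eqref{PFC} in three dimensions, where a body-centered cubic phase is expected \cite{AM}.

Section 2 contains the notation and three lemmas on functions with spectrum near the unit sphere. In Section 3 we bound the interaction energy of such functions from below. Section 4 constructs the exact crystal and completes the proofs.

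\section{Functions with spectrum near the unit sphere}

\textbf{Notation.} The constants $c,C>0$ never depend on $v$, on its period or on $\ep$. For periodic functions we write $v=\sum\hat v_ke^{ik\cdot x}$ and $\|v\|_p=\av{|v|^p}^{1/p}$. A function of $k$ is identified with its Fourier multiplier. We fix a radial Schwartz function $\chi\ge0$ with $\int\chi=1$ and with $\hat\chi$ supported in $B(0,1/4)$, and we put $\chi_\ell=\ell^{-d}\chi(\cdot/\ell)$. We use the weighted norms
\[
\|\phi\|_{m,x}=\sup_y\,(1+|y-x|)^{-6}\sum_{j\le m}|\nabla^j\phi(y)|.
\]

A \emph{polynomial} $G(v)$ of degree $n$ is a finite sum of terms
\[
x\mapsto\int v_{(1)}(x+z_1)\cdots v_{(p)}(x+z_p)\,d\mathfrak m(z),\qquad 0\le p\le n.
\]
Here the $v_{(j)}$ are partial derivatives of $v$, and $\mathfrak m$ is a measure, possibly vector valued, with finite absolute moments of all orders. On functions with spectrum in a fixed compact set, any multilinear multiplier with smooth symbol is a polynomial, since the symbol may be cut off.

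For $\eta\le1/8$, let $\BB_\eta$ be the set of real periodic functions with spectrum in $\{||k|-1|\le\eta\}$. For $v\in\BB_\eta$ put $\delta(x)=\dist_x(v,U_0)$. Choose a minimizer $W^0_x\in\OO(U_0)$, measurably in $x$ and compatibly with the periods of $v$, and define
\[
\rho(x)=\|v-W^0_x\|_{0,x},\qquad\DD^2=\av{\rho^2+\rho^4},\qquad\LL=(1+\|v\|_\infty)\|Lv\|_2 .
\]
Then $\delta\le C\rho\le C(1+\|v\|_\infty)$. The function $v-W_x^0$ is unchanged by convolution with a suitable fixed Schwartz function, so $\|v-W^0_x\|_{m,x}\le C_m\rho(x)$. Hence, if a polynomial $G$ of degree $n$ vanishes on $\OO(U_0)$,
\begin{equation}\label{poly}
|G(v)|\le C(\rho+\rho^n)\quad\text{pointwise.}
\end{equation}

The quotient of the Euclidean group by the symmetries of $U_0$ is a compact manifold. By analyticity, $g\mapsto U_0\circ g$ is an injective immersion of it into $L^2(B(0,1/2))$, hence an embedding. Therefore, for $W,W'\in\OO(U_0)$ and any $x$, there is an isometry $g$ with
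\begin{equation}\label{orbit}
W'=W\circ g,\qquad|g(y)-y|\le C(1+|y-x|)\,\|W-W'\|_{L^2(B(x,1/2))}.
\end{equation}

\begin{lemma}[Comparison of distances]\label{lem:chain}\mbox{}\\
For $v\in\BB_{1/8}$ we have $\DD^2\le C_0\av{\delta^2+\delta^4}$.
\end{lemma}

\begin{proof}
The convolution property just mentioned gives
\[
\rho(x)\le C\int(1+|z|)^{-6}\|v-W_x^0\|_{L^2(B(x+z,1))}\,dz.
\]
Let $n=\lceil|z|\rceil$ and $x_j=x+jz/n$. Two consecutive balls $B(x_j,1)$ share a ball of radius $1/2$. By \eqref{orbit}, the norm under the integral is at most $C(1+|z|)\sum_{j=0}^n\delta(x_j)$. Minkowski's inequality yields $\|\rho\|_p\le C\|\delta\|_p\int(1+|z|)^{-4}dz$, and $d\le3$.
\end{proof}

For two functionals we write $\mathcal Q_1\simeq\mathcal Q_2$ if there is a constant $b$ such that
\[
\mathcal Q_1(v)-\mathcal Q_2(v)=b\av{vLv}+O(\LL\DD)\quad\text{on }\BB_{1/8}.
\]
We write $\gtrsim$ for an inequality up to such terms.

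\begin{lemma}[Reduction to unit wave vectors]\label{lem:shell}\mbox{}\\
Let $2\le n\le4$ and $\mathcal Q(v)=\sum_{k_1+\dots+k_n=0}\Phi\,\hat v_{k_1}\cdots\hat v_{k_n}$, where $\Phi$ is a smooth real function of the products $k_i\cdot k_j$. If the symmetrization of $\Phi$ vanishes when all $|k_j|=1$, then $\mathcal Q\simeq0$.
\end{lemma}

\begin{proof}
We may take $\Phi$ symmetric. Put $h_j=1-|k_j|^2$. We claim that $\Phi=\sum h_j\Phi_j$ for $1/2<|k_j|<2$, with smooth, real, $O(d)$-invariant functions $\Phi_j$. For $n\le3$ the scalar products are affine functions of the $h_j$, and the claim is Taylor's formula.

For $n=4$ let $q_j=k_1+k_{j+1}$ and $s_j=4|q_j|^2/\sum_i|q_i|^2$, for $j=1,2,3$. Note that $\sum|q_j|^2=\sum|k_j|^2$. Modulo the $h_j$, the symbol $\Phi$ is a smooth function $\varphi(s)$ on the triangle $\{s_j\ge0,\ \sum s_j=4\}$.

If $d=3$, every point of the triangle is realized by unit vectors: take alternate vertices of a centered box with sides $\sqrt{s_j}$. So $\varphi=0$. If $d=2$, every boundary point is realized, so $\varphi$ is a smooth multiple of $s_1s_2s_3$. The Gram determinant of $q_1,q_2,q_3$ vanishes in the plane. Its off-diagonal entries are $q_1\cdot q_2=(h_2+h_3-h_1-h_4)/2$ and the like. Thus $s_1s_2s_3$ is a combination of the $h_j$, and the claim follows.

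Consequently $\mathcal Q(v)=\av{Lv\,\Theta(v)}$, where the polynomial $\Theta$ has degree at most $3$ and commutes with isometries. We can cut off its spectrum to $\{||k|-1|\le1/4\}$. By symmetry $\Theta(U_0)=bU_0$ for some $b$. Now \eqref{poly} gives $\|\Theta(v)-bv\|_2\le C(1+\|v\|_\infty)\DD$.
\end{proof}

\begin{lemma}[Rigidity]\label{lem:rig}\mbox{}\\
Let $G$ be a polynomial of degree $2$, with quadratic part $G_2$, such that $G(U_0)=0$ and $|G|$ commutes with isometries. Assume that for every real solution of $L\phi=0$ on $\R^d$ of polynomial growth:
\begin{itemize}
\item[(i)] $G(\phi)=0$ implies $\phi\in\OO(U_0)$;
\item[(ii)] $G'(U_0)\phi=0$ implies that $\phi$ is tangent to $\OO(U_0)$ at $U_0$;
\item[(iii)] $G_2(\phi)=0$ implies $\phi=0$.
\end{itemize}
Then $\DD^2\le C\big(\av{|G(v)|^2}+\LL^2\big)$ on $\BB_{1/8}$.
\end{lemma}

\begin{proof}
Fix $K\ge1$ with $K^2\ge2C_0$. The points where $\rho>K\delta$ contribute at most $\DD^2/2$ to the right side of Lemma \ref{lem:chain}. It is thus enough to prove that at the other points
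\[
\delta(1+\delta)\le C\big(\|G(v)\|_{L^2(B(x,1))}+(1+\delta)\|Lv\|_{L^2(B(x,1))}\big).
\]
Suppose this fails along a sequence $v_n$, with $C=n$. After isometries, $x=0$ and $W_0^0=U_0$. The functions $\phi_n=(v_n-U_0)/\delta_n$ are bounded in every norm $\|\cdot\|_{m,0}$. A subsequence converges in $C^\infty_{\rm loc}$ to some $\phi$, of norm $1$ in $L^2(B(0,1))$, with $L\phi=0$ on this ball. All polynomials of $\phi$ and $U_0$ have polynomial growth and bounded spectrum. They are therefore analytic, and identities valid on the ball hold everywhere.

We may assume that $\delta_n$ has a limit $\delta_*\in[0,\infty]$. If $\delta_*=\infty$, then $G_2(\phi)=0$, against (iii). If $0<\delta_*<\infty$, then $U_0+\delta_*\phi\in\OO(U_0)$ by (i), although its distance to $\OO(U_0)$ is $\delta_*$. If $\delta_*=0$, then $\phi$ is tangent by (ii). But $\phi$ is orthogonal to the tangent space in $L^2(B(0,1))$, because $U_0$ is a nearest point to $v_n$.
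\end{proof}

\section{Lower bound on the interaction energy}

\begin{proposition}[Sharp lower bound near the sphere]\label{prop:main}\mbox{}\\
In both cases there are $\eta\in(0,1/8]$ and $b_0\in\R$ such that
\begin{equation}\label{landau}
\NN_0(v):=\NN(v)+b_0\av{vLv}\ge e_0+c\,\DD^2-C\LL^2\quad\text{for all }v\in\BB_\eta.
\end{equation}
\end{proposition}

Throughout this section $\alpha_q=|q|^2/2-1$, so that $\alpha_{k+l}=k\cdot l$ for unit vectors $k,l$.

\subsection{The cubic case}

\begin{lemma}[Sharing the interaction among the three pairings]\label{lem:id}\mbox{}\\
The polynomials defined by
\begin{align*}
P(\alpha)&=1+8\alpha+248\alpha^2-52\alpha^3-687\alpha^4-176\alpha^5+558\alpha^6+308\alpha^7,\\
Q(\alpha)&=91-136\alpha-54\alpha^2+132\alpha^3,\\
8R(\alpha)&=1437+840\alpha-1748\alpha^2-2548\alpha^3+177\alpha^4+1808\alpha^5+710\alpha^6-36\alpha^7
\end{align*}
are positive on $[-1,1]$, with $P(-1)=32$ and $R(-1)=64$. Let $\alpha+\beta+\gamma=-1$, and put $w=(1-\alpha)^2$ and $y=(\beta-\gamma)^2$. Then, summing over cyclic permutations,
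\begin{equation}\label{id}
\sum_{\rm cyc}\alpha^2\Big[R(\alpha)w+P(\alpha)y+(1+\alpha)^2Q(\alpha)\big(y^2-wy+\tfrac18w^2\big)\Big]=256\sum_{\rm cyc}\alpha^2 .
\end{equation}
\end{lemma}

\begin{proof}
We have $Q=\frac34(4\alpha-3)^2(11\alpha+12)+\frac{23}4\alpha+10>0$. For $P$ we use, on $[0,1]$ and on $[-1,0]$ respectively,
\begin{align*}
P&=1+\alpha(8-31\alpha+35\alpha^2)+\alpha^4(2-3\alpha+6\alpha^2+4\alpha^3)\\
&\qquad+\alpha^2(4\alpha-3)^2(31+73\alpha+63\alpha^2+19\alpha^3),\\
P&=(1+8\alpha+39\alpha^2)+\alpha^2(1+\alpha)\big[(209-426\alpha^2+308\alpha^4)-\alpha(261-250\alpha^2)\big].
\end{align*}
On each of these two intervals, the coefficients of $R$ in the Bernstein basis $\binom7j|\alpha|^j(1-|\alpha|)^{7-j}$ all exceed $18$.

The bracket in \eqref{id} equals
\[
96(1-\alpha)^2(2+\alpha)-320\alpha^3(1-\alpha^2)^3-(w-y)\big[P+(1+\alpha)^2Qy\big],
\]
and $w-y=4(1+\beta)(1+\gamma)$. Put $s=\alpha\beta+\beta\gamma+\gamma\alpha$, $t=\alpha\beta\gamma$ and $p_n=\alpha^n+\beta^n+\gamma^n$. Then $(1+\alpha)(1+\beta)(1+\gamma)=s+t$ and $\alpha^2y=\alpha^2(1+\alpha)^2-4t\alpha$. Since $1+\alpha$ divides $P-32$, the difference of the two sides of \eqref{id} is $S_1-4(s+t)S_2$, where
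\begin{align*}
S_1&=128t-64p_2-160p_3+96p_5+320(p_{11}-3p_9+3p_7-p_5),\\
S_2&=60p_2+176p_3+20p_4-608p_5-328p_6+592p_7+440p_8\\
&\qquad-4t(91p_1-45p_2-190p_3+78p_4+132p_5).
\end{align*}
We apply Newton's recursion $p_n=-p_{n-1}-sp_{n-2}+tp_{n-3}$, with $p_0=3$, $p_1=-1$ and $p_2=1-2s$. It gives for both $S_2$ and $S_1/(4(s+t))$ the value
\[
32-120s+80\big(8s^2-28s^3+11s^4+16st-55s^2t+13t^2-11st^2\big).\qedhere
\]
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:main} in the cubic case]
We introduce the real symmetric tensor fields
\[
T=-\frac12\sum_{k,l}\hat v_k\hat v_l\,(k\cdot l)(k-l)^{\otimes2}e^{i(k+l)\cdot x},\qquad
S=\frac14\sum_{k,l}\hat v_k\hat v_l\,(k\cdot l)(k-l)^{\otimes4}e^{i(k+l)\cdot x}.
\]
For $v=U_0$ only the pairs $l=-k$ contribute. So $S$ is constant and $T=4a^2I$. We set $G=T-4a^2I$.

\medskip
\emph{Step 1.} We check the assumptions of Lemma \ref{lem:rig}. If $H$ is the Hessian of $\phi$, then $T(\phi)=2H^2-\frac12\nabla^2|\nabla\phi|^2$. Hence
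\begin{equation}\label{comm}
\partial_kT_{ij}-\partial_jT_{ik}=2[\partial_iH,H]_{kj}.
\end{equation}
If $T(\phi)$ is constant, $H$ commutes with its derivatives. On a ball where the multiplicities of its eigenvalues are constant, the spectral projectors then have zero derivative. So $H$ is diagonal in a fixed orthonormal basis, and this holds everywhere by analyticity. In these coordinates $\phi$ is a sum of functions of one variable, and $L\phi=0$ gives
\[
\phi=\sum_jA_j\cos(x_j+\vartheta_j),\qquad T(\phi)={\rm diag}(A_j^2).
\]
This proves (i) and (iii).

For (ii), the Hessian of $U_0$ is diagonal with entries $\lambda_j=-2a\cos x_j$. Linearizing \eqref{comm} shows that $\partial_j\partial_k\phi/(\lambda_k-\lambda_j)$ is constant for $j\ne k$. We remove these constants by subtracting multiples of the rotations $x_j\partial_kU_0-x_k\partial_jU_0$. Then $\phi=\sum(b_j\cos x_j+b_j'\sin x_j)$ and $0=G'(U_0)\phi={\rm diag}(4ab_j)$. So $\phi$ is an infinitesimal translation.

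\medskip
\emph{Step 2.} For a symmetric tensor of order four let $\Sigma(S)=|S|^2-|\tr S|^2+\frac18|\tr\tr S|^2$. We claim that
\begin{equation}\label{sos}
256\av{|\nabla v|^4}\simeq\sum_q\Big(R(\alpha_q)|\tr\hat T_q|^2+P(\alpha_q)|\hat T_q|^2+\tfrac14|q|^4Q(\alpha_q)\Sigma(\hat S_q)\Big).
\end{equation}
Let $k_1,\dots,k_4$ be unit vectors with sum zero, and let $\alpha,\beta,\gamma$ be the products of $k_1$ with $k_2,k_3,k_4$. Then $\alpha+\beta+\gamma=-1$, $k_3\cdot k_4=\alpha$, and
\[
|k_1-k_2|^2=|k_3-k_4|^2=2(1-\alpha),\qquad(k_1-k_2)\cdot(k_3-k_4)=2(\beta-\gamma).
\]
The symbols of the two sides of \eqref{sos} are therefore the summands in \eqref{id}, and Lemma \ref{lem:shell} applies.

\medskip
\emph{Step 3.} Choose $\eta$ so that $P,Q,R\ge c$ at $\alpha_q$ for all $|q|\le2+2\eta$. On symmetric tensors over a plane, $\Sigma$ is the squared norm of the traceless part. (Its value on the fourth powers of two unit vectors at angle $\vartheta$ is $\frac18\cos4\vartheta$.) Since $d\le3$, $\Sigma$ is nonnegative on tensors over $q^\perp$. Projecting on these tensors gives, for $q\neq 0$,
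\[
|q|\,\Sigma(\hat S_q)\ge-C|\hat S_q|\,|\hat S_q\,q|.
\]
The last terms in \eqref{sos} thus add up to at least $-C\|\nabla S\|_2\|\dv S\|_2$. We have $\|\nabla S\|_2\le C\DD$ by \eqref{poly}. Also $\|\dv S\|_2\le C\LL$, because $(k-l)\cdot(k+l)=|k|^2-|l|^2$ makes $\dv S$ a sum of products of a derivative of $v$ and a derivative of $Lv$.

Next $\av{v^2}\simeq\frac12\tr\hat T_0$, and by the choice of $a$
\[
-\tfrac14\tr\hat T_0+\tfrac1{16}(\tr\hat T_0)^2+\tfrac1{32}|\hat T_0|^2=e_0+\tfrac1{16}(\tr\hat G_0)^2+\tfrac1{32}|\hat G_0|^2.
\]
Since $\hat T_q=\hat G_q$ for $q\ne0$, we obtain $\NN(v)\gtrsim e_0+c\av{|G|^2}$. Lemma \ref{lem:rig} and Young's inequality give \eqref{landau}.
\end{proof}

\subsection{The hexagonal case}

Here we must also account for the cubic term, and beat stripes up to the end of the range \eqref{range}. We set
\[
B=\frac1{3a},\qquad A_2=\frac23B-1,\qquad A_0=\frac32-A_2,\qquad t_*=6a^2.
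\]
By \eqref{amu} we have $0<A_0<2$, $A_2>-\frac12$, $2A_0t_*=2\mu+\frac43a$ and $A_0t_*^2=-4e_0$. Let
\[
p_\nu(t)=(A_0-\nu)(t-t_*)^2+A_2t^2+4a^2(B-\nu)t.
\]
Then $p_0(t)=\frac32t^2-2\mu t-4e_0$ is positive on $[0,\infty)$. This is clear if $\mu\le0$. If $\mu>0$, then $a>2/15$, and the minimum is $-4a^2(15a^2-8a+\frac23)$, which is positive by \eqref{amu}. We fix $0<\nu<\min(A_0,1/72)$ such that $p_\nu\ge c$ on $[0,\infty)$.

\begin{proof}[Proof of Proposition \ref{prop:main} in the hexagonal case]
We take $\eta=1/8$. The even function
\[
g(\alpha)=\tfrac32+(1-\alpha^2)\big(2A_2-4\nu(4\alpha^2-1)^2\big)
\]
is positive on $[-1,1]$, and $g(-1/2)=B$. So there is a smooth real radial function $m(q)$, supported in $\{||q|-1|\le1/4\}$ and equal to $1$ on the unit circle, with $B|q|^2m^2\le g(\alpha_q)$ on its support.

Let $D=-i\partial_1+\partial_2$, whose symbol is $k\in\mathbb C$. For $\ell\ge1$ define
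\begin{gather*}
X=v\nabla D^6v-(D^6v)\nabla v,\qquad Z=m(v^2)-2av,\\
t_\ell=\chi_\ell*|\nabla v|^2,\qquad M=\chi_\ell*(Dv)^2 .
\end{gather*}
The polynomial $G=(X,\,t_1-t_*,\,\nabla Z)$ vanishes at $U_0$ and does not depend on $\ell$.

\medskip
\emph{Step 1.} We check the assumptions of Lemma \ref{lem:rig}. For (iii), $t_1=0$ gives $\nabla\phi=0$ and so $\phi=0$.

If $G(\phi)=0$, then $\phi\ne0$, and $X=0$ gives $D^6\phi=\omega\phi$ for a constant $\omega$. The distribution $\hat\phi$ is annihilated by $|k|^2-1$ and by $k^6-\omega$. After a rotation, $\phi$ is thus a combination of the plane waves with $k\in\mathcal K$. Let $a_1,a_2,a_3$ be its amplitudes at the cube roots of unity. The equation $\nabla Z=0$ reads $\bar a_2\bar a_3=aa_1$, and cyclically. Hence $a_1a_2a_3=a|a_j|^2$ for each $j$. So $|a_j|=a$ and $a_1a_2a_3>0$, which means that $\phi$ is a translate of $U_0$.

If $G'(U_0)\phi=0$, then $D^6\phi-\phi=\omega U_0$ for a constant $\omega$. Conjugating and applying $D^6$ gives $\phi-D^6\phi=\bar\omega U_0$, so $\omega$ is imaginary. We subtract an infinitesimal rotation to get $\omega=0$. As before $\phi$ is then a combination of six plane waves, now with $\bar a_2+\bar a_3=a_1$ and cyclically. The $a_j$ are therefore imaginary with sum zero, and $\phi$ is an infinitesimal translation.

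\medskip
\emph{Step 2.} Define $\omega_\ell$ by $\omega_\ell(\alpha_q)=\hat\chi_\ell(q)^2\in[0,1]$. Let $\sigma\ge0$ be smooth, with $\sigma(\alpha)+\sigma(-\alpha)=1$ and $\sigma=0$ on $[1/8,\infty)$. Put
\[
f=\sigma g-\omega_\ell\big((A_0-\nu)\alpha^2+A_2\big)-\nu\omega_1\alpha^2 .
\]
For $\alpha\ge-31/32$ we have $f=\sigma g\ge0$. For $-1\le\alpha\le-31/32$ the factor of $\omega_\ell$ is positive, and
\[
f\ge g-A_0\alpha^2-A_2\ge(\tfrac32+A_2-36\nu)(1-\alpha^2)\ge0.
\]
Moreover $f(-1)=0$. We claim that
\begin{equation}\label{hexsos}
\av{v^4}\simeq\av{(A_0-\nu)t_\ell^2+\nu t_1^2+A_2|M|^2+\nu|X|^2}+\sum_qf(\alpha_q)\big|(\widehat{v^2})_q\big|^2 .
\end{equation}

Four unit vectors of the plane with sum zero are, up to order, $k,-k,l,-l$. Let $\alpha=k\cdot l$ and $\bar\omega_\ell=\omega_\ell(\alpha)+\omega_\ell(-\alpha)$. The real parts of the symbols, summed over the three pairings, are
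\[
v^4:\ 3,\qquad t_\ell^2:\ 1+\alpha^2\bar\omega_\ell,\qquad|M|^2:\ 2\alpha^2-1+\bar\omega_\ell,\qquad|X|^2:\ 4(1-\alpha^2)(4\alpha^2-1)^2,
\]
and $f(\alpha)+f(-\alpha)$ for the last sum. So \eqref{hexsos} follows from the definition of $f$ and Lemma \ref{lem:shell}.

The last sum in \eqref{hexsos} is at least
\[
B\av{|\nabla m(v^2)|^2}\simeq\av{B|\nabla Z|^2+\tfrac43v^3-\tfrac43av^2}.
\]
Since $\av{v^2}\simeq\av{t_\ell}=\av{t_1}$, completing the squares gives
\begin{equation}\label{hexmid}
4(\NN(v)-e_0)\gtrsim\nu\av{|G|^2}+\av I,\qquad I=(A_0-\nu)(t_\ell-t_*)^2+A_2|M|^2+(B-\nu)J,
\end{equation}
where $J=\chi_\ell*|\nabla Z|^2$. The constants implicit in $\gtrsim$ depend on $\ell$. Those in the next two steps do not.

\medskip
\emph{Step 3.} The coefficient $A_2$ may be negative, so we control $M$ by $J$. Put $Y=D(m(v^2))\,Dv$ and $r=|\chi_\ell*Y|$. Since $|M|\le t_\ell$, we can write $|M|=st_\ell$ with $0\le s\le1$. The identity $2a(Dv)^2=Y-DZ\,Dv$ and the Cauchy--Schwarz inequality give $2ast_\ell\le r+\sqrt{Jt_\ell}$. Therefore
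\[
J\ge4as\sqrt{Jt_\ell}-4a^2s^2t_\ell\ge4a^2s^2t_\ell-4asr,
\]
and
\begin{equation}\label{Ibound}
I\ge s^2p_\nu(t_\ell)-Csr\ge-C\min(r,r^2).
\end{equation}

\medskip
\emph{Step 4.} We estimate $r$. If three unit vectors have sum $q=0$, then $k_1^2+k_2^2+k_3^2=0$ in $\mathbb C$. So the symmetrized symbol of $Y$ vanishes where $q=0$ and all $|k_j|^2=1$. These five real equations have independent differentials there. The symbol is thus of the form
\[
iq\cdot\Phi_0+\sum_j(1-|k_j|^2)\Phi_j
\]
with smooth $\Phi_j$. As it is even, we can take $\Phi_0$ odd.

Accordingly $\chi_\ell*Y=\chi_\ell*(\dv Y_1+Y_2)$, where we may cut off the spectrum of $Y_1$ to $|q|\le1/2$. On $\OO(U_0)$ the polynomial $Y_1$ is constant, and the constant is zero because $\Phi_0$ is odd. Hence
\[
|Y_1|\le C(\rho+\rho^3),\qquad|Y_2|\le(1+\rho^2)\,K*|Lv|
\]
for some fixed $K\in L^1$. Since $\int|\nabla\chi_\ell|\le C/\ell$, we get $r\le r'+r''$ with
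\[
\|r'\|_2\le C(\DD/\ell+\LL),\qquad\|r''\|_1\le C(\DD^2/\ell+\LL\DD).
\]
Now $\min(r,r^2)\le4r'^2+2r''$, so \eqref{Ibound} yields $\av I\ge-C(\DD^2/\ell+\LL^2+\LL\DD)$.

We insert this bound and Lemma \ref{lem:rig} in \eqref{hexmid}, fix $\ell$ large, and conclude by Young's inequality.
\end{proof}

\section{The crystalline ground state for fixed $\ep$}

In this section $o(1)$ refers to $\ep\to0$ and is uniform in the competitor and in its period. Only a bounded number of derivatives is ever used, and $m$ denotes a large fixed integer.

\subsection{The stress-free crystal}

We say that a functional is \emph{stationary} at a $\Lambda$-periodic function $U$ if its derivative vanishes both under $\Lambda$-periodic perturbations and under linear deformations $U\circ(I+sA)$.

Let $\theta$ and $b$ be parameters, $\kappa^2=1-\ep^2b$ and $\te=\ep/(\theta\kappa^2)$. If $u(x)=\ep\theta v(\kappa x)$, then
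\begin{gather*}
\ep^{-4}\EE_\ep(u)=E(v):=\frac1{2\te^2}\av{(Lv)^2}+\NN_\ep(v),\\
\NN_\ep(v)=\NN(\theta v(\kappa\,\cdot))+\theta^2\kappa^2b\av{vLv}+\tfrac12\theta^2\ep^2b^2\av{v^2}.
\end{gather*}
We denote by $n_\ep(v)$ and $n_0(v)$ the $L^2$ gradients of $\NN_\ep$ and $\NN_0$. They are local polynomials of degree $3$, with at most two derivatives on each factor.

\begin{lemma}[Construction of the crystal]\label{lem:crystal}\mbox{}\\
For small $\ep$ there are $\theta=1+O(\ep^2)$, $b=b_0+O(\ep^2)$ and a symmetric function $V\perp U_0$, bounded in $H^{2m}$, such that $E$ is stationary at $U=U_0+\te^2V$.
\end{lemma}

\begin{proof}
Let $\Pi$ remove the frequencies in $\mathcal K$. We solve
\[
\av{U_0\,n_\ep(U)}=0,\qquad2\te^2\av{LV\Delta V}+\tfrac d{d\lambda}\NN_\ep(U(\lambda\,\cdot))\big|_{\lambda=1}=0,\qquad L^2V+\Pi n_\ep(U)=0
\]
for $(\theta,b,V)$. The system is smooth in $\ep^2$, and triangular at $\ep=0$. There the first equation is $\theta\partial_\theta\NN(\theta U_0)=0$, which has the simple root $\theta=1$. The second is affine in $b$, with slope $-2\av{U_0^2}$. Its root is $b_0$, by \eqref{landau} applied to $U_0(\lambda\,\cdot)$. The third determines $V$, since $L$ is invertible on the range of $\Pi$. The implicit function theorem applies.

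As $n_\ep(U)$ is symmetric, the first and third equations make up the Euler--Lagrange equation of $E$. The derivative of $E(U\circ A)$ at $A=I$ is a matrix that commutes with the point group of $U_0$, hence a multiple of $I$. Its trace vanishes by the second equation.
\end{proof}

From now on $\theta,b,U$ are those of the lemma, and $u_\ep=\ep\theta U(\kappa\,\cdot)$.

\subsection{Uniform estimates for critical points}

\begin{lemma}[Smallness]\label{lem:small}\mbox{}\\
For small $\ep$, every periodic critical point $u$ of $\EE_\ep$ is smooth and satisfies $\|u\|_{C^m}\le C\ep^{1/4}$.
\end{lemma}

\begin{proof}
Since $d\le3$, $u\in H^2_{\rm loc}$ implies that $u^3$ and $|\nabla u|^2\nabla u$ are in $L^2_{\rm loc}$. The equation then gives $u\in H^3_{\rm loc}$, and smoothness follows because $H^2_{\rm loc}$ is an algebra. By the same interior estimates, it suffices to bound the $H^2$ norm on every unit ball by $C\ep^{1/4}$.

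Let $p=|u|$ in the hexagonal case and $p=|\nabla u|$ in the cubic case. Set
\[
\lambda=\ep^{-1}(1+\|u\|_\infty)^{1/2},\qquad\omega=\exp\big(-\sqrt{1+|x-x_0|^2/\lambda^2}\big),\qquad\mathcal I=\int\omega\big((Lu)^2+p^4\big).
\]
We multiply the equation by $\omega u$, integrate over $\R^d$, and use $|\nabla^j\omega|\le C\lambda^{-j}\omega$. Young's inequality gives
\[
\mathcal I\le C\ep^2\int\omega(u^2+|\nabla u|^2).
\]
In the cubic case we have used here that $\lambda^{-1}|u|p^3\le\frac12p^4+C\lambda^{-4}u^4$ and $\lambda^{-4}u^2\le\ep^4$.

The identity $\int\omega(u^2-|\nabla u|^2)=\int(\omega uLu+u\nabla u\cdot\nabla\omega)$ bounds the last integral by $C\int\omega((Lu)^2+p^2)$. Hence
\[
\mathcal I\le C\ep^4\lambda^d\le C\ep(1+\|u\|_\infty)^{3/2}.
\]
On the other hand, interior regularity gives
\[
\|u\|_{H^2(B(x_0,1))}\le C(\mathcal I^{1/2}+\mathcal I^{1/4})\le C\ep^{1/4}(1+\|u\|_\infty)^{3/4}.
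\]
In the cubic case this uses Poincar\'e's inequality and $\int\zeta u=\int(\zeta Lu+\nabla\zeta\cdot\nabla u)$ for a cutoff $\zeta$. Since $x_0$ is arbitrary and $H^2\subset L^\infty$, we get $\|u\|_\infty\le C\ep^{1/4}$, and the lemma follows.
\end{proof}

Let $\vartheta(k)\in[0,\pi/2]$ be smooth and radial, equal to $0$ near the unit sphere and to $\pi/2$ for $||k|-1|\ge\eta$. We write
\[
\tilde v=(\cos\vartheta)\,v\in\BB_\eta .
\]
Then $\tilde U=U_0$. In particular $U$ and $U_0$ have the same symmetries, and $W\mapsto\tilde W$ is a bijection from $\OO(U)$ to $\OO(U_0)$.

For the rest of the paper $v$ is a periodic critical point of $E$, except in identities between functionals. By Lemma \ref{lem:small},
\begin{equation}\label{vsmall}
\ep(1+\|v\|_{C^m})=o(1).
\end{equation}
The quantities $W_x^0,\rho,\DD,\LL$ now refer to $\tilde v$, and $W_x\in\OO(U)$ is defined by $\tilde W_x=W^0_x$.

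\begin{lemma}[Control of the other modes]\label{lem:slave}\mbox{}\\
For small $\ep$ and all $x$ we have $\|v-W_x\|_{m,x}\le C\rho(x)$.
\end{lemma}

\begin{proof}
Both $v$ and $W_x$ solve $L^2v+\te^2n_\ep(v)=0$, so
\[
v-W_x=\tilde v-W_x^0-\te^2(1-\cos\vartheta)L^{-2}\big(n_\ep(v)-n_\ep(W_x)\big).
\]
The multiplier $(1-\cos\vartheta)L^{-2}$ is smooth and of order $-4$. Its kernel and the first two derivatives of the kernel are integrable with all their moments. The last term therefore has norm at most $C\ep^2(1+\|v\|_{C^m})^2\|v-W_x\|_{m,x}$, and it is absorbed thanks to \eqref{vsmall}.
\end{proof}

\subsection{A refined lower bound on the energy}

We separate the part of the energy that Proposition \ref{prop:main} controls. Put
\[
\Gamma=(\sin\vartheta)L,\qquad\Theta(v)=\tan(\vartheta/2)L^{-1}\int_0^1n_0\big(\tilde v+s(v-\tilde v)\big)\,ds .
\]
These are polynomials in the sense of Section 2. Since $1-\cos\vartheta=\tan(\vartheta/2)\sin\vartheta$, every smooth periodic $v$ satisfies
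\begin{equation}\label{split}
E(v)=\frac1{2\te^2}\av{(L\tilde v)^2}+\NN_0(\tilde v)+\av{F(v)},\qquad F(v)=\frac{(\Gamma v)^2}{2\te^2}+\Gamma v\,\Theta(v)+F_1(v).
\end{equation}
Here $F_1$, the density of $\NN_\ep-\NN_0$, is a local polynomial of degree $4$ with coefficients $o(1)$.

By \eqref{landau}, $\NN_0(\tilde v)$ is stationary at $U$. So are $E$ and $\av{(L\tilde v)^2}$, and hence so is $\av F$. Moreover
\begin{equation}\label{Fprime}
F'(U)\phi=\big(LV+\Theta(U)\big)\Gamma\phi+\te^2LV\,\Theta'(U)\phi+F_1'(U)\phi .
\end{equation}
We have $LV=-L^{-1}\Pi n_\ep(U)$ and $\Theta(U)=L^{-1}\Pi n_0(U_0)+o(1)$. Thus \emph{all coefficients in \eqref{Fprime} are $o(1)$ in $C^m$.}

We denote Taylor remainders by $\Rem_WF=F(v)-F(W)-F'(W)(v-W)$.

\begin{lemma}[The first order terms are negligible]\label{lem:key}\mbox{}\\
We have
\[
\av{F(v)}-\av{F(U)}=\av{(\chi*\chi*\Rem_{W_x}F)(x)}+o(1)\av{\rho^2},
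\]
where the first mean on the right is taken in $x$.
\end{lemma}

\begin{proof}
\emph{Step 1.} We write $F'(U)$ as a divergence. By \eqref{Fprime}, $F'(U)\phi(y)$ is a superposition of terms $c(y)\phi_{(1)}(y+z)$, where $\phi_{(1)}$ is a derivative of $\phi$ and $c=o(1)$ is $\Lambda$-periodic. The superposition is against fixed measures with finite moments. We use the Leibniz rule and
\[
c(y)\phi(y+z)-c(y-z)\phi(y)=\dv\int_0^1z\,c(y-z+sz)\,\phi(y+sz)\,ds .
\]
This gives $F'(U)\phi=\dv\A\phi+c_0\phi$. The vector valued operator $\A$ has the same form as $F'(U)$, again with coefficients $o(1)$, and $c_0$ is $\Lambda$-periodic. Stationarity forces $c_0=0$.

After averaging over the point group, $\A$ is equivariant under the symmetries of $U$. We can then transport it by isometries to operators $\A_W$, for $W\in\OO(U)$, such that $F'(W)=\dv\A_W$ and
\begin{equation}\label{transport}
\A_{W\circ g}(\phi\circ g)=(\nabla g)^{-1}(\A_W\phi)\circ g .
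\end{equation}

\medskip
\emph{Step 2.} We claim that for every affine vector field $\xi(y)=y_0+Ay$,
\begin{equation}\label{noflux}
\chi*\A_W(\xi\cdot\nabla W)=0 .
\end{equation}
It suffices to take $W=U$. We have $\A(\xi\cdot\nabla U)=\sum_i\xi_i\,\A(\partial_iU)+\Xi_A$, with $\Xi_A$ periodic. Since $U$ is even, \eqref{transport} shows that $\A(\partial_iU)$ is even and $\Xi_A$ is odd. So $\av{\Xi_A}=0$.

Taking the divergence and using $\dv\A(\partial_iU)=\partial_iF(U)$, we find
\[
F'(U)(\xi\cdot\nabla U)-\xi\cdot\nabla F(U)=\sum_{i,j}A_{ij}\,\A(\partial_iU)_j+\dv\Xi_A .
\]
The left side is the derivative at $s=0$ of $F(U\circ g_s)\circ g_s^{-1}$, where $g_s={\rm id}+s\xi$. Its mean vanishes by stationarity. As $A$ is arbitrary, $\av{\A(\partial_iU)}=0$. The spectrum of $\A(\xi\cdot\nabla U)$ is thus contained in $\{|k|\ge1\}$, which proves \eqref{noflux}.

\medskip
\emph{Step 3.} Put $j_W=\chi*\A_W(v-W)$. We claim that
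\begin{equation}\label{jdiff}
|j_{W_x}(y)-j_{W_y}(y)|\le o(1)\,\tau^2,\qquad\tau=(1+|x-y|)^6(\rho(x)+\rho(y)).
\end{equation}
By \eqref{orbit}, $W_y=W_x\circ g$, where $\xi=g-{\rm id}$ satisfies $|\xi(z)|\le C\tau(1+|z-y|)$. We write
\[
j_{W_x}-j_{W_y}=\chi*\A_{W_x}(W_y-W_x)+\chi*(\A_{W_x}-\A_{W_y})(v-W_y).
\]
In the first term, $W_y-W_x=\xi\cdot\nabla W_x+O\big(\tau^2(1+|z-y|)^2\big)$, and the same holds for the derivatives. The linear part drops out by \eqref{noflux}.

The second term, evaluated at $y$, is bounded by $o(1)\,\tau\|v-W_y\|_{m,y}$. This is immediate if $\tau\ge1$, and otherwise follows from \eqref{transport} and the mean value theorem. Lemma \ref{lem:slave} now gives \eqref{jdiff}.

\medskip
\emph{Step 4.} For each $W\in\OO(U)$ we have $\chi*F(W)=\av{F(U)}$, and so
\[
\chi*F(v)=\av{F(U)}+\dv j_W+\chi*\Rem_WF .
\]
We convolve once more with $\chi$, evaluate at $x$ with $W=W_x$, and take the mean in $x$. The middle term becomes the mean of $\int\nabla\chi(x-y)\cdot j_{W_x}(y)\,dy$. By \eqref{jdiff}, replacing $j_{W_x}(y)$ by $j_{W_y}(y)$ costs $o(1)\av{\rho^2}$. After this replacement we have the divergence of a periodic field, whose mean is zero.
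\end{proof}

\begin{proposition}[Refined lower bound]\label{prop:final}\mbox{}\\
For small $\ep$, every periodic critical point $v$ of $E$ satisfies $E(v)-E(U)\ge c\,\DD^2$.
\end{proposition}

\begin{proof}
Let $W=W_x$ and $\phi=v-W$. From \eqref{split},
\[
\Rem_WF=\frac{(\Gamma\phi)^2}{2\te^2}+\Gamma\phi\,\big(\Theta(v)-\Theta(W)\big)+\Gamma W\,\Rem_W\Theta+\Rem_WF_1 .
\]
The first two terms add up to at least $-\frac12\te^2(\Theta(v)-\Theta(W))^2$, and $\Gamma W=O(\ep^2)$. With $\rho=\rho(x)$, Lemma \ref{lem:slave} gives
\[
\Rem_WF(y)\ge-(1+|y-x|)^{36}\big(C\ep^2(\rho^2+\rho^6)+o(1)(\rho^2+\rho^4)\big).
\]
By \eqref{vsmall}, $\ep\rho=o(1)$. Since $\chi\ge0$, Lemma \ref{lem:key} implies $\av{F(v)}-\av{F(U)}\ge-o(1)\DD^2$. We insert this and \eqref{landau} in \eqref{split}:
\[
E(v)-E(U)\ge(c-o(1))\DD^2+\Big(\frac1{2\te^2}-C(1+\|\tilde v\|_\infty)^2\Big)\|L\tilde v\|_2^2 .
\]
The last bracket is positive by \eqref{vsmall}.
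\end{proof}

\subsection{Proofs of Theorems \ref{th1} and \ref{th2}}

\begin{proof}[Proof of Theorem \ref{th1}]
On any torus $\EE_\ep$ is coercive in $H^2$, as one sees from $\av{u^2-|\nabla u|^2}=\av{uLu}$. It is also weakly lower semicontinuous, so it has a minimizer. This minimizer is a critical point, and its energy is at least $\EE_\ep(u_\ep)$ by Proposition \ref{prop:final}.

If $\EE_\ep(u)=\EE_\ep(u_\ep)$, then $u$ is itself a minimizer on its torus, and $\DD=0$. Thus $\rho(x)=0$ for some $x$, and $v=W_x$ on all of $\R^d$ by Lemma \ref{lem:slave}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{th2}]
Lemma \ref{lem:slave} gives $\dist_x(u,u_\ep)\le C\ep\rho(\kappa x)$. So \eqref{stab} is a consequence of Proposition \ref{prop:final}.

For large $N$ there is a matrix $A$, with $|A-I|\le C/N$, that maps $N\Z^d$ into $\kappa^{-1}\Lambda$. The function $u_\ep\circ A$ is then admissible on $\R^d/N\Z^d$. By stationarity $\EE_\ep(u_\ep\circ A)\le\EE_\ep(u_\ep)+C\ep^2N^{-2}$. Together with \eqref{stab} this proves Item 2.
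\end{proof}

\begin{proof}[Proof of Corollary \ref{cor}]
Fix $\mu_0$ in the range \eqref{range}, with its $U_0$ and $\NN_0$, and let $\mu$ be a second parameter in Lemma \ref{lem:crystal}. The rest of Section 4 only uses that $\NN_\ep\to\NN_0$ and that $V$ is bounded. It therefore applies to all $(\ep,\mu)$ near $(0,\mu_0)$. Hence $\ep_0$ is locally uniform in $\mu$, and $\av{u_\ep}=O(\ep^3)$ is continuous in $(\ep,\mu)$.

Put $\phi=u-\ep/3$ and $r=(\mu+\frac13)\ep^2$. Then $\mathcal F(\phi)-\EE_\ep(u)$ depends only on $\av u$. So $u_\ep-\ep/3$ is, up to isometries, the only minimizer of $\mathcal F$ among periodic fields with the same mean.

For fixed small $r$, this mean is a continuous function of $\mu$, equal to $-\sqrt{r/(3+9\mu)}\,(1+O(r))$ on compact subintervals of \eqref{range}. The image of \eqref{range} under $\mu\mapsto3+9\mu$ is the interval in the statement. By the intermediate value theorem every $\bar\phi<0$ with $r/\bar\phi^2\in I$ is attained. The case $\bar\phi>0$ follows from the symmetry $\phi\mapsto-\phi$.
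\end{proof}

\end{document}
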